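# Stability of Riemann solutions with arbitrarily strong contact and rarefaction waves for the Vlasov–Poisson–Boltzmann, Boltzmann and Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove time-asymptotic stability of the composite wave associated with a one-dimensional Riemann solution of gas dynamics, with no smallness condition on its contact discontinuity or its rarefaction waves. Only the shocks, if there are any, must be weak. The result holds for the bipolar Vlasov–Poisson–Boltzmann system, the hard-sphere Boltzmann equation and the Navier–Stokes–Fourier equations. The temperature ratio is arbitrary, and kinetic perturbations need only decay polynomially in velocity.

## 1. Introduction

### 1.1 The equations

Let $x\in\mathbb R$, $\xi\in\mathbb R^3$, $\mathcal T=\partial_t+\xi_1\partial_x$ and $\partial_1=\partial_{\xi_1}$. With $d\sigma$ the uniform probability on $S^2$, the hard-sphere collision operator is

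$$Q(f,g)=\iint|\xi-\xi_*|\,[f(\xi')g(\xi_*')-f(\xi)g(\xi_*)]\,d\sigma\, d\xi_*,\qquad \xi',\xi_*'=\tfrac12(\xi+\xi_*\pm|\xi-\xi_*|\sigma).$$

Let $F$ and $H$ be the sum and the difference of the two species' densities. The bipolar Vlasov–Poisson–Boltzmann (VPB) system is

$$\mathcal TF+E\partial_1H=Q(F,F),\qquad \mathcal TH+E\partial_1F=Q(H,F),\qquad E_x=\int H\,d\xi. \tag{1.1}$$

The Boltzmann equation is the case $H=E=0$.

Write $U=(v,u,\theta)$, $\rho=1/v$ and $M_U=\rho(2\pi\theta)^{-3/2}e^{-|\xi-u|^2/2\theta}$. Decompose $F=M_U+G$, where $G$ has zero mass, momentum and energy. In the mass coordinate $y$, defined by $dy=\rho\,dx-\rho u_1dt$,

$$v_t=u_{1y},\qquad u_t+p_ye_1=\tau_y+\mathsf f,\qquad \theta s_t=J:=q_y+\tau\cdot u_y+\mathsf g. \tag{1.2}$$

Here $p=\theta/v$, $s=\log v+c_v\log\theta$, $c_v=3/2$, and

$$\tau=-\int\xi_1\xi\, G,\quad q=-\tfrac12\int(\xi_1-u_1)|\xi-u|^2G,\quad \mathsf f=vEe_1\int H,\quad \mathsf g=vE\int(\xi_1-u_1)H.$$

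The Navier–Stokes–Fourier (NSF) system is (1.2) with any $c_v>0$, $\mathsf f=\mathsf g=0$, $\tau=\mu(\theta)u_y/v$ and $q=\kappa(\theta)\theta_y/v$. The coefficients $\mu=\operatorname{diag}(\mu_1,\mu_2,\mu_3)$ and $\kappa$ are smooth and positive. For (1.1), $\mu$ and $\kappa$ denote the Chapman–Enskog coefficients. We put $c_p=c_v+1$, $\gamma=c_p/c_v$ and $\lambda=\sqrt{\gamma p/v}$.

### 1.2 Previous results

Solutions with different states at $x=\pm\infty$ are expected to approach a viscous version of the Riemann solution of the Euler equations.

For bipolar VPB, Li, Wang, Yang and Zhong [2] proved this for a single weak shock or rarefaction. Li, Wang and Wang [1], our starting point, treated a weak contact wave between two weak rarefactions.

For the Boltzmann equation, single waves were treated in [3, 5, 6], and the rarefaction–contact–shock pattern by Wang and Yu [7]. Hydrodynamic limits to Riemann solutions are proved in [8, 9]. These results restrict the wave strength and measure perturbations against one global Maxwellian, which must be close to all the local ones.

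For NSF, contact waves were treated in [6, 10, 11], and patterns with a contact wave and shocks by Kang, Vasseur and Wang [12] and by Huang and Lee [13]. Large perturbations are allowed in [14, 15, 16]. In all these works the contact wave is weak. Strong rarefactions without a contact wave are stable [17]. The results on strong contact waves that I know of concern $\gamma$ close to $1$ [18], or a half-line, where the boundary supplies a Poincaré inequality [19].

### 1.3 The composite wave

Fix a Riemann solution without vacuum and with $u_2=u_3=0$. It consists of a left wave, a contact discontinuity and a right wave, labelled $-,c,+$. Any of them may be trivial. The middle states $U^*_\pm$ share a pressure $p_*$ and a velocity $u_*e_1$.

**Contact wave.** Let $a(\theta)=p_*\kappa(\theta)/(c_p\theta)$. Let $\Theta(y/\sqrt t)$ be the monotone solution of $\Theta_t=(a(\Theta)\Theta_y)_y$ with limits $\theta^*_\pm$. It exists for all positive limits [20]. Put

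$$U^c=\big(\Theta/p_*,\ (u_*+a(\Theta)\Theta_y/p_*)e_1,\ \Theta\big).$$

**Rarefactions.** If the wave $\pm$ is a rarefaction, put $\delta_\pm=0$. As in [21], let $U^\pm(t,y)$ be the Euler simple wave whose speed $\pm\lambda(U^\pm)$ solves the inviscid Burgers equation with $\tanh$ data joining the two extreme speeds.

**Shocks.** If the wave $\pm$ is a shock, let $\delta_\pm>0$ be the drop of $u_1$ across it and $\sigma_\pm$ its Lagrangian speed. Let $U^\pm$ be the fluid part of its travelling wave (see §2), centred where $u_1$ equals the mean of its limits and evaluated at

$$y_\pm=y-\sigma_\pm t-X_\pm(t).$$

In the kinetic case, $G^S$ denotes the sum of the non-fluid parts of these shifted waves. At the state $U^*_\pm$ define $\lambda_\pm=\pm\lambda$ and

$$r_\pm^\theta=\frac{(\gamma-1)p}{\lambda_\pm},\quad r_\pm=\Big(-\frac1{\lambda_\pm},e_1,r^\theta_\pm\Big),\quad \Lambda_\pm=\frac{\gamma+1}{2v},\quad \nu_\pm=\frac{\mu_1}v+\frac{\kappa(r_\pm^\theta)^2}{v\theta}.$$

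Let $m_\pm=(1+e^{-\Lambda_\pm\delta_\pm y_\pm/\nu_\pm})^{-1}$ and $\delta_S=\delta_-+\delta_+$. The composite wave and the shifts are defined by

$$\bar U=U^-+U^c+U^+-U^*_--U^*_+,\qquad \dot X_\pm=\Lambda_\pm\int(u_1-\bar u_1)\,m_\pm'\,dy,\quad X_\pm(t_0)=0. \tag{1.3}$$

The right side of this ODE is bounded and Lipschitz in $X$, so the shifts exist as long as the solution does.

### 1.4 Results

Let $\|f\|_{\mathcal X}^2=\sum_{i+j\le2}\|\langle\xi\rangle^k\partial_y^i\partial_1^jf\|^2_{L^2_{y,\xi}}$ and

$$\mathsf N(t)=\|F-M_{\bar U}\|_{\mathcal X}+\|H\|_{\mathcal X}+\|E\|_{L^2}.$$

**Theorem 1 (VPB and Boltzmann).** *Let $k\ge8$ and let $\mathcal K$ be any compact subset of $\{v>0,\theta>0\}$. There are $\delta_0,c,C>0$ with the following property. For every Riemann solution as above with values in $\mathcal K$ and $\delta_S\le\delta_0$, there is $T_0$ such that data for (1.1) at a time $t_0\ge T_0$ with $\mathsf N(t_0)\le\delta_0$ generate a unique global solution in the class of Lemma 10. The solution preserves $F\pm H\ge0$ and satisfies*

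$$\sup_{t\ge t_0}\mathsf N(t)\le C\big(\mathsf N(t_0)+t_0^{-1/6}+\delta_S^{3/2}\big). \tag{1.4}$$

*The quantity*

$$\sup_y\|\langle\xi\rangle^k(F-M_{\bar U}-G^S)\|_{L^2_\xi}+|\dot X_-|+|\dot X_+|$$

*tends to $0$ as $t\to\infty$ and belongs to $L^4(t_0,\infty)$. Moreover $\|\langle\xi\rangle^kH\|_{L^2}+\|E\|_{H^1}\le Ce^{-c(t-t_0)}$.*

**Theorem 2 (NSF).** *For any $\gamma>1$, $\mu$ and $\kappa$, global existence and (1.4) hold for NSF under the same hypotheses, with $\mathsf N=\|U-\bar U\|_{H^2}$. The quantity $\|U-\bar U\|_\infty+|\dot X_-|+|\dot X_+|$ tends to $0$ and belongs to $L^4(t_0,\infty)$.*

**Corollary 3.** *Let $U^E(x/t)$ be the Riemann solution in Eulerian coordinates. In Theorem 1, $F(t,x)-M_{U^E(x/t)}\to0$ as $t\to\infty$, uniformly for $x/t$ at any fixed positive distance from the speeds of the discontinuities. When $H=E=0$, the functions $F(t_0+t/\mathrm{Kn},x/\mathrm{Kn},\xi)$ are therefore global Boltzmann solutions with Knudsen number $\mathrm{Kn}$ that converge to $M_{U^E}$ off the discontinuities as $\mathrm{Kn}\to0$.*

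For the rarefaction–contact–rarefaction pattern of [1], **there is no restriction on wave strength**. To my knowledge this is new even for a single contact wave of NSF on the line with general $\gamma$, and for a single strong rarefaction of the Boltzmann equation. For VPB, composite patterns containing shocks appear to be new even at small amplitude.

The condition $t_0\ge T_0$ means that the initial waves are separated and wide compared with the mean free path. Strong shocks are not covered.

### 1.5 Method

The proof has three main ingredients.

1. Derivatives are estimated without any linear loss of the zeroth-order dissipation (§5). Second derivatives can then be used freely in the zeroth-order estimate.
2. A strong contact wave produces terms of critical size $1/t$ with large coefficients. We control them in triangular order: first sound, by a Morawetz-type multiplier, then entropy, by a normal form and a ground-state substitution (§3).
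3. We replace the global Maxwellian weight by $(M_U+\varepsilon\langle\xi\rangle^{-2k})^{-1}$. The spectral gap survives uniformly in $\varepsilon$, and differentiating this weight costs no power of $\xi$ (§4).

We also use established ideas: the decomposition of [3, 4], the field damping of [2], compensating functionals [27], and the Povzner-type gain for polynomial weights [25]. The treatment of shocks is the weight-and-shift method of [12, 24]. Estimate (3.11) is a variant of the heat-kernel inequality of [11].

## 2. The waves

Constants depend only on $\mathcal K$, $k$ and the gas. Unless stated otherwise, $\|\cdot\|$ is the $L^2$ norm. We choose, in this order, $\varepsilon$ (in §5), a small $\delta$, then $\delta_0\le\delta^2$, and finally $T_0\ge\delta^{-4}$.

Put $\Phi=U-\bar U=(\varphi,\psi,\chi)$. Let $\mathcal A=\|U_y\|_{H^1}+\|G\|_{\mathcal X}+\|H\|_{\mathcal X}+\|E\|$, keeping only the first term for NSF. We work under the bootstrap assumption

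$$\|\Phi\|+\mathcal A\le\delta. \tag{2.1}$$

By the wave bounds below, $\|\Phi\|_{H^2}+|\dot X_\pm|\lesssim\delta$, and $U$ stays in a fixed compact set $\mathcal K'$. Sobolev norms of order at most two in $x$ and in $y$ are equivalent.

### Shock profiles

We quote the following from [22, 23]. For a shock of small strength $\epsilon$ and Eulerian speed $\mathsf s$, NSF has a travelling wave $U_{NS}(x-\mathsf st)$, and the hard-sphere Boltzmann equation has a travelling wave $\mathsf F(x-\mathsf st,\xi)$. For all $j\ge0$,

$$|\partial_x^j(U_{NS}-U_{NS}(\pm\infty))|\le C_j\epsilon^{j+1}e^{-c_j\epsilon|x|}\ \ (\pm x\ge0),\qquad \|\partial_x^j(\mathsf F-M_{U_{NS}})\|\le C_j\epsilon^{j+2}e^{-c_j\epsilon|x|}.$$

The last norm is an $L^2_\xi$ norm with a growing Gaussian weight. The constants are locally uniform in the end states.

Fix a small $c_2>0$ and set

$$w_0=(t+y^2)^{-1/2},\quad w_\pm=\delta_\pm e^{-c_2\delta_\pm|y_\pm|},\quad w_S=w_-+w_+,\quad w=w_0+w_S,$$

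$$D=\|\Phi_y\|^2+\|w\Phi\|^2.$$

For a shock, $U^\pm_y$, $\mathsf F'$, the non-fluid part $\mathsf G$ and the fluxes $\tau^\pm,q^\pm$ are $O(w_\pm^2)$, with any fixed polynomial weight in $\xi$. Their derivatives of orders one to three are $O(\delta_\pm w_\pm^2)$. Also $\delta_\pm m_\pm'\lesssim w_\pm^2$, so (1.3) gives $\|w_\pm\dot X_\pm\|^2\lesssim D$.

**Lemma 4.** *If $\delta_0$ is small enough, each shock satisfies $|U^\pm_y+\delta_\pm m_\pm'r_\pm|\le\delta w_\pm^2$.*

*Proof.* Drop the label, write $\epsilon$ for the strength, and let $l$ mark the left state. Consider first the NSF profile. We have $\sigma=\lambda_\pm+O(\epsilon)$, $-\sigma v_y=u_{1y}$ and $-\sigma\theta s_y=q_y+\tau\cdot u_y$. Hence

$$U_y=u_{1y}r+O(\epsilon w_\pm^2),\qquad s-s_l=-q/(\sigma\theta)+O(\epsilon^3).$$

Insert this in $\tau_1=p-p_l-\sigma(u_1-u_{1l})$ and expand $p(v,s)$. Since $p_{vv}/2\lambda^2=\Lambda$ and $p_s=\lambda_\pm r^\theta$,

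$$\nu u_{1y}=C_*(u_1-u_{1l})+\Lambda(u_1-u_{1l})^2+O(\epsilon^3)$$

for a constant $C_*$. Letting $y\to\infty$ gives $C_*=\Lambda\epsilon+O(\epsilon^2)$. Thus $n=(u_{1l}-u_1)/\epsilon$ solves $n_y=(\Lambda\epsilon/\nu)n(1-n)+O(\epsilon^2)$. By the quoted bounds, this equation and the formula for $U_y$ also hold for the Boltzmann profile.

Centring translates the profile by $O(1/\epsilon)$ and gives $n(0)=m(0)$. By Gronwall's lemma, $(n_y-m')/\epsilon\to0$ on bounded sets of $\epsilon y$ as $\epsilon\to0$. For large $|\epsilon y|$, use the exponential bounds and the smallness of $c_2$. ∎

### The other waves

Superscripts $R$ and $S$ denote sums over the rarefactions and over the shocks. Put

$$\tilde U_y=U_y-U^S_y=\Phi_y+U^c_y+U^R_y.$$

With $\zeta=y/\sqrt t$, the equation $(a\Theta')'=-\zeta\Theta'/2$ shows that the derivatives of $\Theta(\zeta)$ have Gaussian decay. The rarefactions satisfy $u^R_{1y}\ge0$, $\|U^R_y\|_{L^j}\lesssim t^{-1+1/j}$ and $\|U^R_{yy}\|_{L^j}\lesssim t^{-1}$ for $1\le j\le\infty$, and they approach their end states exponentially outside their fans [21]. None of this needs smallness. Thus

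$$\begin{gathered}|U^c_y|\lesssim\sqrt t\,w_0^2,\quad |U^c_t|+|u^c_y|\lesssim w_0^2,\quad |U^R_y|\lesssim w_0,\quad |\bar U_t|+|\bar U_{yy}|\lesssim t^{-1}+w_S^2,\quad \|\bar U_y\|_{L^1}\lesssim1,\\ \|u^c_t\|_{L^1\cap L^2}+\|V_y\|_\infty+\|V_y\|^2+\|V_{yy}\|_{L^1\cap L^\infty}\lesssim t^{-1}\quad\text{for }V\in\{u^c,U^R\}.\end{gathered} \tag{2.2}$$

Let $3c_1=\min_{\mathcal K}\lambda$. An *interaction term* $\iota$ is a function bounded by $C'e^{-c'(t+|y|)}$, where $C',c'$ may depend on the shock strengths. The three waves differ from constants by interaction terms outside the sectors $y<-c_1t$, $|y|<c_1t$ and $y>c_1t$ respectively. So a derivative of one wave, multiplied by a derivative of another or by the difference between $\bar U$ and that wave, is an interaction term. We take $T_0$ so large that each interaction term below is at most $w_0^{10}$. We often absorb them without mention.

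Finally set

$$b_S=w_S^2(|\Phi|+|\Phi_y|)+\sum w_\pm^2|\dot X_\pm|+w_0^{10},\qquad b=|\tilde U_y|^2+b_S.$$

From $\|w_0^2\|\lesssim t^{-3/4}$, $|\tilde U_y|\lesssim|\Phi_y|+w_0$, $|\tilde u_y|\lesssim|\psi_y|+t^{-1}$ and $w_S\tilde U_y=w_S\Phi_y+\iota$, we get

$$\|b\|^2+\int\Big(|\tilde U_y|b_S+(|\tilde u_y|+w_S^2)|\tilde U_y|^2\Big)dy\lesssim\mathcal C:=\delta D+t^{-3/4}D^{1/2}+t^{-3/2}. \tag{2.3}$$

## 3. The fluid estimate

This section applies to any solution of (1.2) satisfying (2.1). Time derivatives are taken at fixed $y$. Define $\tau^\sharp,q^\sharp$ by

$$\tau=\tau^S+\mu\tilde u_y/v+\tau^\sharp,\qquad q=q^S+\kappa\tilde\theta_y/v+q^\sharp,$$

and put

$$\mathcal B=t^{-4/3}+\|(\tau^\sharp,q^\sharp,\tilde u_{yy},(\tau-\tau^S)_y,\mathsf f)\|^2+\|(\mathsf f,\mathsf g)\|_{L^1}.$$

**Proposition 5.** *There is a functional $\mathcal F$ with $c\|\Phi\|^2-C\|\Phi_y\|^2\le\mathcal F\le C\|\Phi\|_{H^1}^2$ and*

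$$\mathcal F'+cD\le C\mathcal B.$$

### Negligible terms

Let $\mathcal N=\delta D+\mathcal B+(\mathcal BD)^{1/2}$. Write $\mathcal O$ for any function whose $L^2$ norm is $\lesssim\delta D^{1/2}+\mathcal B^{1/2}$. Call $S$ *negligible*, written $S\equiv0$, if

$$S=S_1+\partial_y\mathcal O+w\mathcal O,\qquad \|S_1\|_{L^1}\lesssim t^{-1}+D+\mathcal B.$$

Call $g$ a *multiplier* if $\|g\|+\|g\|_\infty\lesssim\delta$ and $\|g_y\|^2+\|wg\|^2\lesssim D+\mathcal B$. The components of $\Phi$ are multipliers. Since $\|g\|_\infty\lesssim(D+\mathcal B)^{1/4}$ and $t^{-1}\le\mathcal B^{3/4}$,

$$\Big|\int gS\Big|\lesssim\mathcal N\quad\text{if $g$ is a multiplier and }S\equiv0. \tag{3.1}$$

Both classes are stable under multiplication by a bounded function whose derivative is $O(w+|\Phi_y|)$. Smooth functions of $(U,\bar U)$ have this property.

Put $\varpi=p-\bar p$, $\Xi=\sum\dot X_\pm U^\pm_y$, $\alpha=\kappa/(c_pv)$ and $a=a(\Theta)$. Let $\mathring\partial_t\bar U=\bar U_t+\Xi$ be the time derivative with the shifts frozen. By construction,

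$$\mathring\partial_t\bar v=\bar u_{1y},\qquad \mathring\partial_t\bar u+\bar p_ye_1=\tau^S_y+u^c_t+\iota,\qquad \bar\theta\,\mathring\partial_t\bar s=\bar J:=c_p\Theta_t+q^S_y+\tau^S\cdot u^S_y+\iota.$$

In particular $|\bar J|\lesssim w_0^2+\delta w_S^2$. Subtracting from (1.2) gives

$$\varphi_t=\psi_{1y}+\mathcal O,\qquad \psi_{1t}+\varpi_y=\mathcal O, \tag{3.2}$$

$$\psi_t+\varpi_ye_1-\Xi^u\equiv(\mu\psi_y/v)_y,\qquad J-\bar J\equiv c_p\mathcal J_y,\quad \mathcal J:=\alpha\chi_y+(\alpha-a)\Theta_y. \tag{3.3}$$

Indeed, by (2.2) the terms $u^c_t$, $(\mu(u^c+u^R)_y/v)_y$, $(\kappa\theta^R_y/v)_y$ and $(\tau-\tau^S)\cdot\tilde u_y$ are of type $S_1$. The terms $(\tau-\tau^S)\cdot u^S_y$ and $\tau^S\cdot\tilde u_y$ are of type $w\mathcal O$. Note also that $(\alpha-a)\Theta_y=O(w_0|\Phi|)+\iota$.

### Step 1. Relative entropy

For a function of $(v,s)$, let $(\,\cdot\,|\,\cdot\,)$ denote its first-order Taylor remainder in those variables. The function $p$ is convex and $\theta$ has positive definite Hessian. Hence $p(U|\bar U)\ge0$ and

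$$\eta:=c_v\theta(U|\bar U)+\tfrac12|\psi|^2\simeq|\Phi|^2.$$

From $d(c_v\theta)=\theta\,ds-p\,dv$ we compute

$$\begin{aligned}\eta_t+(\varpi\psi_1)_y={}&-p(U|\bar U)\bar u_{1y}+\Big(\theta(U|\bar U)-\frac{\chi^2}\theta\Big)\frac{\bar J}{\bar\theta}+\frac\chi\theta(J-\bar J)\\&+\psi\cdot(\psi_t+\varpi_ye_1-\Xi^u)-\partial_{\bar U}\eta\cdot\Xi.\end{aligned}$$

Multiply by $W=1+\sqrt{\delta_+}\,m_+-\sqrt{\delta_-}\,m_-$, which satisfies $W=1+O(\delta)$ and $|W_y|\lesssim\delta w_S$. Integrate, use (3.1) and (3.3), and discard the rarefaction term, which is nonpositive. With $\langle g\rangle_\pm=\int g\,m_\pm'dy$ we obtain

$$\frac d{dt}\int W\eta+\int\Big(\frac{\psi_y\cdot\mu\psi_y}v+\frac{\kappa\chi_y^2}{v\theta}\Big)\le\sum_{\rm shocks}\mathcal S_\pm+C\|w_0\Phi\|D^{1/2}+C\mathcal N, \tag{3.4}$$

where

$$\mathcal S_\pm=-\int p(U|\bar U)u^\pm_{1y}-\dot X_\pm\int\partial_{\bar U}\eta\cdot U^\pm_y\mp\sqrt{\delta_\pm}\,\big\langle(\sigma_\pm+\dot X_\pm)\eta-\varpi\psi_1\big\rangle_\pm.$$

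Fix a shock. Put $\Phi^\perp=\Phi-\psi_1r_\pm$, $P_1^2=\delta_\pm\langle\psi_1^2\rangle_\pm$ and $P_2^2=\delta_\pm\langle|\Phi^\perp|^2\rangle_\pm$. At $U^*_\pm$ the quadratic part of $\eta$ is

$$\tfrac12|\psi|^2+\frac{\varpi^2}{2\lambda^2}+\frac{\theta}{2c_p}(s-\bar s)^2,$$

with $\varpi$ and $s-\bar s$ linearized. It equals $1$ at $\Phi=r_\pm$, where the quadratic part of $p(U|\bar U)$ equals $\Lambda_\pm$. By Lemma 4 and (1.3), the first two terms of $\mathcal S_\pm$ add up to

$$\Lambda_\pm P_1^2-2\Lambda_\pm\delta_\pm\langle\psi_1\rangle_\pm^2+O(P_1P_2+P_2^2+\mathcal N).$$

Completing the square $(\psi_1-\varpi/\lambda_\pm)^2$ shows that the quadratic part of $\pm(\lambda_\pm\eta-\varpi\psi_1)$ is at least $c|\Phi^\perp|^2$. So the third term is at most $-cP_2^2/\delta+C\mathcal N$. The cubic errors here are controlled by

$$\sqrt{\delta_\pm}\,\big\langle(|\Phi|+|\dot X_\pm|)|\Phi|^2\big\rangle_\pm\lesssim D^{1/2}\|\Phi\|_\infty^2\lesssim\delta D.$$

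Legendre's inequality $\int_0^1m(1-m)g_m^2\,dm\ge2\operatorname{Var}g$ reads, in the variable $y$,

$$\nu_\pm\int g_y^2\,dy\ge2\Lambda_\pm\delta_\pm\big(\langle g^2\rangle_\pm-\langle g\rangle_\pm^2\big).$$

Apply it to $\psi_1$ and $\chi$, restricted to $\pm y\ge c_1t$ and extended continuously by constants. On that half-line $U=U^*_\pm+O(\delta)$, and off it $m'_\pm$ is an interaction term. Since $\chi=r^\theta_\pm\psi_1+O(|\Phi^\perp|)$, the dissipation in (3.4) over this half-line is at least

$$2\Lambda_\pm\big(P_1^2-\delta_\pm\langle\psi_1\rangle_\pm^2\big)-C(P_1P_2+P_2^2+\mathcal N).$$

Thus $\mathcal S_\pm$, minus three quarters of this dissipation, is at most

$$-\tfrac12\Lambda_\pm P_1^2+C(P_1P_2+P_2^2)-cP_2^2/\delta+C\mathcal N\le-c(P_1^2+P_2^2)+C\mathcal N.$$

Integrating $|\Phi(y)|^2\le2|\Phi(y')|^2+2|y-y'|\,\|\Phi_y\|^2$ against $w_\pm^2(y)m_\pm'(y')$ gives $\|w_\pm\Phi\|^2\lesssim P_1^2+P_2^2+\|\Phi_y\|^2$.

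It remains to recover $\varphi_y$. By (3.2) and $-\varpi_y=(p\varphi_y-\chi_y)/v+O(|\bar U_y||\Phi|)$,

$$-\frac d{dt}\int\psi_1\varphi_y+c\|\varphi_y\|^2\le C\big(\|(\psi_y,\chi_y)\|^2+\|w_0\Phi\|^2+\mathcal N\big).$$

For a small fixed $\beta>0$, the functional $\mathcal F_1=\int(W\eta-\beta\psi_1\varphi_y)$ therefore satisfies

$$\mathcal F_1'+cD\le C\|w_0\Phi\|^2+C\mathcal N. \tag{3.5}$$

For a strong contact wave the constant in front of $\|w_0\Phi\|^2$ is large. The next two steps control this term.

### Step 2. Sound

From $p_t=-\lambda^2u_{1y}+J/(c_vv)$ we get

$$\varpi_t+\bar\lambda^2\psi_{1y}=-(\lambda^2-\bar\lambda^2)u_{1y}+\frac{J-\bar J}{c_vv}+O(w^2|\Phi|+|\Xi|).$$

Let $\omega=t^{-1/2}\exp(K\arctan(y/\sqrt t))$. Then $\omega_y=K\sqrt t\,w_0^2\,\omega$, while $|(\bar\lambda^2)_y|\lesssim\sqrt t\,w_0^2+t^{-1}+w_S^2$. For a large fixed $K$,

$$\omega_y\ge cw_0^2,\qquad(\omega\bar\lambda^2)_y\ge cw_0^2-Ct^{-1/2}(t^{-1}+w_S^2),\qquad|\omega_t|\lesssim t^{-3/2}.$$

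Both $\sqrt t\,\omega\psi_1$ and $\sqrt t\,\omega\varpi$ are multipliers. Hence (3.1) and (3.3) give

$$\frac d{dt}\int\omega\psi_1\varpi=\frac12\int\big(\omega_y\varpi^2+(\omega\bar\lambda^2)_y\psi_1^2\big)+O\Big(t^{-3/2}+t^{-1/2}(D+\mathcal N)+t^{-1/2}\int|\Phi|^2|\psi_y|\Big).$$

The last term is $\lesssim t^{-1/2}\|\Phi\|^{3/2}D^{3/4}\lesssim\delta D+t^{-2}$. Since $t^{-1/2}\le\delta$, the functional $\mathcal F_2=-\int\omega\psi_1\varpi$ satisfies

$$\mathcal F_2'+c\|w_0(\psi_1,\varpi)\|^2\le C\mathcal N,\qquad|\mathcal F_2|\lesssim\delta\|\Phi\|^2. \tag{3.6}$$

### Step 3. Entropy

**Lemma 6.** *The equation $Z_t=(aZ)_{yy}$ has a solution $Z(\zeta)$ with $c\le Z\le C$ and $|Z'|\le Ce^{-c\zeta^2}$.*

*Proof.* Regard $a$ as a function of $\zeta$. Solve $(aY')'+\frac\zeta2Y'-\frac12Y=0$ with $Y(0)=0$, $Y'(0)=1$, and put $Z=Y'$. Differentiation gives the required equation. By reflection it suffices to consider $\zeta\ge0$.

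The derivative of $aZ\exp\int_0^\zeta\frac{\varsigma\,d\varsigma}{2a}$ has the sign of $Y$. Hence $Z$ is positive, with a uniform lower bound on each bounded interval. The function $j=(aZ)'=\frac12(Y-\zeta Z)$ satisfies

$$j'=-\frac\zeta{2a}(j-a'Z),\qquad j(0)=0.$$

Thus $|j|\le Ce^{-c\zeta^2}\sup_{[0,\zeta]}Z$. By Gronwall's lemma $Z$ is bounded, so $j$ and $Z'$ have Gaussian decay. Finally, for $\zeta\ge\zeta_1\ge1$,

$$Z(\zeta)\ge Z(\zeta_1)-Ce^{-c\zeta_1^2}\ge Y(1)/\zeta_1-Ce^{-c\zeta_1^2}.$$

This is positive for a large fixed $\zeta_1$. ∎

In this step only, add $\|w_0\varpi\|^2$ to $\mathcal B$ in the definitions of $\mathcal O$, $\equiv$ and multipliers. Then (3.1) holds with $\mathcal N_1=\mathcal N+\|w_0\varpi\|D^{1/2}$ in place of $\mathcal N$.

Let $\Pi=(p/p_*)^{1/c_p}$. The potential temperature $\vartheta=\theta/\Pi=(p_*e^s)^{1/c_p}$ satisfies $\vartheta_t=J/(c_p\Pi)$. Put $z_0=\vartheta-\bar\vartheta$. Then

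$$z_{0t}=\frac{J-\bar J}{c_p\Pi}+O(|\bar J\varpi|)+\nabla\vartheta(\bar U)\cdot\Xi\equiv\frac{\mathcal J_y}\Pi\equiv\Big(\frac{\mathcal J}\Pi\Big)_y.$$

The shift term is negligible by Lemma 4, because $\nabla\vartheta(U^*_\pm)\cdot r_\pm=0$. The last equivalence uses $|\Pi_y|\lesssim|\varpi_y|+|\bar p_y|$ and $|\bar p_y|\lesssim|U^R_y|+w_S^2+\iota$.

We have $\chi=\bar\Pi z_0+B\varpi$ for a smooth function $B(U,\bar U)$. So $\chi_y=\bar\Pi z_{0y}+B\varpi_y+\mathcal O$. When $p=p_*$, $\alpha$ equals $a(\vartheta)$. Hence

$$(\alpha-a)\Theta_y=a_yz_0+O(w_0|\varpi|+w_0|\Phi|^2)+\iota.$$

Let $\bar B$ be the value of $\alpha B/\Pi$ at $U=\bar U$. Since $\bar\Pi/\Pi=1+O(\delta)$ and $(\bar\Pi-1)a_y=\iota$, we conclude that

$$z_{0t}\equiv(\alpha z_{0y}+a_yz_0+\bar B\varpi_y)_y. \tag{3.7}$$

The cross-diffusion $\bar B\varpi_y$ is not small. We remove it by the normal form

$$z=z_0+(\bar B\psi_1)_y.$$

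By (3.2) and (2.2), $(\bar B\psi_1)_t=-\bar B\varpi_y+\mathcal O$. Also $(z-z_0)_y=\mathcal O$ and $w(z-z_0)=\mathcal O$, because $\|\psi_{yy}\|^2\lesssim\mathcal B$. Therefore $z$ is a multiplier and

$$z_t\equiv(\alpha z_y+a_yz)_y. \tag{3.8}$$

Write $z=Zh$. Since $(\alpha-a)Z_yh=\mathcal O$, Lemma 6 turns (3.8) into

$$Zh_t\equiv(\alpha Zh_y)_y+(aZ)_yh_y. \tag{3.9}$$

Multiply by $h$. The terms in $h^2$ add up to $\frac12(Z_t-(aZ)_{yy})h^2=0$, so

$$\frac d{dt}\int Zh^2+c\|h_y\|^2\le C\mathcal N_1. \tag{3.10}$$

Fix $\Omega\in C_c^\infty(-1,1)$ with integral $1$, and put $I=t^{-1/4}\int h\,\Omega(y/\sqrt t)\,dy$. Then $|I|\lesssim\|h\|$ and $t^{-1/2}|I|\lesssim\|w_0h\|$, so $It^{-1/4}\Omega(y/\sqrt t)$ is a multiplier. Moreover

$$I'=\frac I{4t}+t^{-1/4}\int\Big(h_t+\frac y{2t}h_y\Big)\Omega(y/\sqrt t)\,dy.$$

Multiplying by $2I$ and using (3.9) gives

$$-(I^2)'+\frac{I^2}{2t}\le Ct^{-1/2}|I|\,\|h_y\|+C\mathcal N_1. \tag{3.11}$$

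Hardy's inequality gives $\|w_0(h-h(0))\|\le2\|h_y\|$. Also $|h(0)-t^{-1/4}I|\lesssim t^{1/4}\|h_y\|$. Hence $\|w_0h\|^2\lesssim\|h_y\|^2+I^2/t$. For a small fixed $\beta>0$, the functional $\int Zh^2-\beta I^2$ is therefore nonnegative, and its derivative is at most $-c\|w_0h\|^2+C\mathcal N_1$.

For $i=2,3$, (3.3) and Lemma 4 give $\psi_{it}\equiv(\mu_i\psi_{iy}/v)_y$. The same argument applies to $\psi_i$, with $Z=1$ and no drift term. Adding the three functionals, we obtain $0\le\mathcal F_3\lesssim\|\Phi\|_{H^1}^2$ with

$$\mathcal F_3'+c\|w_0(z_0,\psi_2,\psi_3)\|^2\le C\mathcal N+C\|w_0\varpi\|D^{1/2}. \tag{3.12}$$

### End of the proof of Proposition 5

We have $|\Phi|\lesssim|\psi|+|\varpi|+|z_0|$. By (3.5), (3.12) and Young's inequality, a large fixed $K_3$ gives

$$(\mathcal F_1+K_3\mathcal F_3)'+cD\le C\|w_0(\psi_1,\varpi)\|^2+C\mathcal N.$$

By (3.6), a large fixed $K_2$ then gives $\mathcal F'+cD\le C\mathcal N$ for $\mathcal F=\mathcal F_1+K_2\mathcal F_2+K_3\mathcal F_3$. No constant depends on $\delta$. Taking $\delta$ small and applying Young's inequality to $\mathcal N$ finishes the proof. ∎

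## 4. A weight for arbitrary temperature ratios

Let $U\in\mathcal K'$ and $M=M_U$. Put $\tilde Q(f,g)=Q(f,g)+Q(g,f)$, $Lf=\tilde Q(M,f)$ and $L'f=Q(f,M)$. A *collision invariant* is an element of $\operatorname{span}(1,\xi,|\xi|^2)$. Let $Pf$ be the product of $M$ and a collision invariant that has the same five moments as $f$. Put $f^\perp=f-Pf$ and $f^\circ=f-vM\int f$. Define

$$N=M+\varepsilon\langle\xi\rangle^{-2k},\qquad(f,g)=\int\frac{fg}N\,d\xi,\qquad|f|^2=(f,f),\qquad|f|_\pm=|\langle\xi\rangle^{\pm1/2}f|.$$

In §§4–5, constants written $C$ or $c$ are independent of $\varepsilon$. Those hidden in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on it. For fixed $\varepsilon$ we have $1/N\simeq\langle\xi\rangle^{2k}$ and $\langle\xi\rangle|\partial_UN|+|\partial_1N|\lesssim N$.

Let $\pi$ be a polynomial of degree at most five with bounded coefficients. Since $1-M/N=\varepsilon\langle\xi\rangle^{-2k}/N$ and $k\ge8$, the Cauchy–Schwarz inequality gives

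$$|\pi M|_+\le C,\qquad\Big|\int\pi f\Big|\le C|f|_-,\qquad\Big|(\pi M,f)-\int\pi f\Big|\le C\sqrt\varepsilon\,|f|_-. \tag{4.1}$$

**Lemma 7.** *For all small $\varepsilon$, uniformly in $U\in\mathcal K'$:*

1. $|Lf|_-+|L'f|_-\le C|f|_+$.
2. *$-(Lg,g)\ge c|g|_+^2$ if $Pg=0$, and $-(L'g,g)\ge c|g|_+^2$ if $\int g=0$.*
3. $|Q(f,g)|_-\lesssim|f|_+|g|+|f||g|_+$.

*Proof.* Let $Q^+$ be the gain term, which is symmetric in its arguments. Let $\nu=\int|\xi-\xi_*|M_*\,d\xi_*=\rho|\xi|+O(1)$. The kernels of $L+\nu$ and $L'+\nu$ are dominated by that of

$$Kf=2Q^+(M,f)+M\int|\xi-\xi_*|f_*\,d\xi_*.$$

Its adjoint in $L^2(d\xi)$ is $K^*g=\iint|\xi-\xi_*|M_*(g'+g_*'+g_*)\,d\sigma\, d\xi_*$, and $K(Mg)=MK^*g$.

*Two pointwise bounds.* As $|\xi|\to\infty$ with $\xi_*$ fixed, $|\xi'|^2/|\xi|^2$ becomes uniformly distributed on $[0,1]$. By dominated convergence,

$$K^*\langle\xi\rangle^n=\Big(\frac4{n+2}+o(1)\Big)\nu\langle\xi\rangle^n\qquad(n>0). \tag{4.2}$$

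Carleman's formula is

$$Q^+(f,g)(\xi)=\frac1\pi\int\frac{f(\xi')}{|\xi-\xi'|}\int_{(z-\xi)\perp(\xi'-\xi)}g(z)\,dz\,d\xi'.$$

For $g=\langle z\rangle^{-j}$ with $j>3$, the plane integral is $\frac{2\pi}{j-2}\langle d\rangle^{2-j}$, where $d$ is the distance from the plane to $0$. We have $d^2\ge|\xi|^2-|\xi'|^2$. Take $f=M$ and split at $|\xi'|=|\xi|^{1/2}$. This gives

$$K\langle\xi\rangle^{-j}\le\Big(\frac4{j-2}+o(1)\Big)\nu\langle\xi\rangle^{-j}. \tag{4.3}$$

*Schur test.* Let $A=\langle\xi\rangle^6$. Use (4.2) with $n=6$ and (4.3) with $j=2k-6\ge10$. We obtain a bounded positive function $\beta$, equal to $3/4$ outside a ball, with

$$K^*A\le\beta\nu A,\qquad K(AN)\le\beta\nu AN.$$

The second inequality is linear in $N$, so $\beta$ does not depend on $\varepsilon$. By Cauchy–Schwarz, $(Kf)^2\le K(AN)\,K(f^2/(AN))$. Therefore

$$\int\frac{(Kf)^2}{\beta\nu N}\le\int\frac{\beta\nu f^2}N. \tag{4.4}$$

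This proves (1). The same proof gives (4.4) for $N=\langle\xi\rangle^{-2k}$. Using (4.2) with $n=4,8$, it also gives

$$|\langle\xi\rangle^{\pm1}Kf|_-\le C|\langle\xi\rangle^{\pm1}f|_+. \tag{4.5}$$

*Coercivity.* We use IMS localization. Let the angle $\alpha(\xi)$ be $0$ for $\langle\xi\rangle\le R$, $\pi/2$ for $\langle\xi\rangle\ge R^2$, and affine in $\log\langle\xi\rangle$ in between. Put $g_1=g\cos\alpha$ and $g_2=g\sin\alpha$. Since

$$1-\cos(\alpha(\xi)-\alpha(z))\le\frac C{\log^2R}\Big(\frac{\langle\xi\rangle}{\langle z\rangle}+\frac{\langle z\rangle}{\langle\xi\rangle}\Big),$$

(4.5) shows that $(Lg,g)$ differs from $(Lg_1,g_1)+(Lg_2,g_2)$ by at most $C|g|_+^2/\log^2R$. For large $R$, (4.4) gives $-(Lg_2,g_2)\ge\frac14(\nu g_2,g_2)$.

On the support of $g_1$ we have $|N/M-1|\le C_R\varepsilon$. The classical spectral gap [26] states that $-\int fLf/M\ge c\int\langle\xi\rangle(f^\perp)^2/M$. Together with (1), it gives

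$$-(Lg_1,g_1)\ge c|g_1|_+^2-C|Pg_1|_+^2-C_R\varepsilon|g|_+^2.$$

If $Pg=0$, then $|Pg_1|_+=|P(g-g_1)|_+\le C|g|/R$. Choose $R$ large and then $\varepsilon$ small. The proof for $L'$ is identical, using its classical gap, in which $f^\circ$ replaces $f^\perp$ [2].

*Bilinear bound.* Let $N_0=\langle\xi\rangle^{-2k}$. One of the two colliding velocities has modulus at least $|\xi|/\sqrt2$, and by symmetry we may take it to be $z$. Carleman's formula then gives $Q^+(N_0,N_0)\le C\langle\xi\rangle N_0$. Now divide

$$Q^+(f,g)^2\le Q^+(N_0,N_0)\,Q^+(f^2/N_0,g^2/N_0)$$

by $\langle\xi\rangle N_0$ and integrate. This proves (3) for $Q^+$. The loss term is immediate. ∎

By (4.1) and Lemma 7, every $f$ satisfies

$$(Lf,f)\le-c|f^\perp|_+^2+C\sqrt\varepsilon|f|_+^2,\qquad(L'f,f)\le-c|f^\circ|_+^2+C\sqrt\varepsilon|f|_+^2. \tag{4.6}$$

By Lax–Milgram, $L$ is an isomorphism from $|\cdot|_+$ to $|\cdot|_-$ on functions with zero moments. These spaces do not depend on $U$, so $L^{-1}$ is smooth in $U$.

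## 5. The derivative estimate

**Proposition 8.** *Under (2.1), for both VPB and NSF, there are functionals $\mathcal E,\mathcal D\ge0$ such that*

$$\mathcal E'+c\mathcal D\lesssim\mathcal C,\qquad\mathcal B\lesssim\mathcal D+\mathcal C+t^{-4/3}, \tag{5.1}$$

$$\|\Phi_y\|^2\lesssim\mathcal E+\delta^2\|\Phi\|^2+t^{-1/2},\qquad\mathcal E\lesssim\mathcal A^2+\delta_S^3,\qquad\mathcal E\lesssim\mathcal D+D+t^{-1/2}. \tag{5.2}$$

*In (5.1), $c$ may depend on the fixed value of $\varepsilon$.*

We first treat VPB, in Eulerian coordinates. The weight $N$ is built on the solution's own state $U(t,x)$. For functions of $(x,\xi)$, $\|\cdot\|$ and $\|\cdot\|_\pm$ are the $L^2_x$ norms of $|\cdot|$ and $|\cdot|_\pm$. By (2.1), $|U_t|+|U_x|\lesssim\delta$, so $|\mathcal TN|+|N_t|\lesssim\delta N$.

### 5.1 Unknowns and error terms

We evaluate each shock profile $\mathsf F=\mathsf M+\mathsf G$ at the point $\mathsf x(t,x)$ whose mass coordinate in the profile is $y_\pm$. Since $\sigma_\pm=\rho^\pm(\mathsf s-u_1^\pm)$,

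$$\mathsf x_x=\rho/\rho^\pm,\qquad\mathsf x_t=-\mathsf s-(\rho u_1-\rho^\pm u_1^\pm+\dot X_\pm)/\rho^\pm. \tag{5.3}$$

We need one velocity derivative of the profile:

$$\|\partial_1\mathsf F''\|\lesssim\delta_\pm^{3/2}. \tag{5.4}$$

To prove it, let $M^*$ and $L_*$ correspond to the constant state $U^*_\pm$, and write

$$(\xi_1-\mathsf s)\mathsf G'=L_*\mathsf G+\tilde Q(\mathsf M-M^*,\mathsf G)+Q(\mathsf G,\mathsf G)-(\xi_1-\mathsf s)\mathsf M'.$$

Apply a difference quotient $\Delta$ in $\xi_1$. The function $\Delta\mathsf G$ has zero moments, and $Q$ commutes with velocity translations. Take the $H^2_{\mathsf x}$ inner product with $\Delta\mathsf G$, using the weight of the state $U^*_\pm$. The transport term vanishes. If $Y$ is the $H^2_{\mathsf x}$ norm of $\Delta\mathsf G$ with values in $|\cdot|_+$, Lemma 7 gives $Y^2\lesssim\delta_\pm Y^2+\delta_\pm^{3/2}Y$. This proves (5.4).

With sums taken over the shocks, define

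$$f=F_x-\sum\mathsf F'=\ell M+g,\quad Pg=0,\qquad\tilde G=G-G^S=L^{-1}(\xi_1\ell M)^\perp+R.$$

Here $\ell=\ell_0+\sum_{i=1}^3\ell_i\xi_i+\ell_4|\xi|^2$, and $|\ell|$ is the norm of its coefficients. Set

$$d^2=|\ell_x|^2+|g|_+^2+|g_x|_+^2+|R|_+^2+\sum_{i\le2}\big(|\partial_x^iH|_+^2+|\partial_x^iE|^2\big),\qquad\mathcal D=\int d^2dx.$$

Let $\mathcal D_0$ be $\mathcal D$ without the term in $R$. Taking moments of $f$ shows that $\ell M=\partial_UM\cdot V$ with

$$V=\rho\tilde U_y+\sum A(U,U^\pm)U^\pm_y, \tag{5.5}$$

where $A$ is smooth and vanishes when $U=U^\pm$. Hence $V=\rho\tilde U_y+O(b_S)$ and $|\tilde U_{yy}|\lesssim|\ell_x|+b$. From $G_x=F_x^\perp$ and (5.3), $\tilde G_x=g+O(b)$.

With $\mathsf n=|\tilde U_y|+w_S^2$ we have $\mathsf n|\ell|\lesssim b$ and

$$|f|_++|\tilde G|_+\lesssim|\ell|+d,\qquad|F_x|_++|G|_++|U_t|\lesssim\mathsf n+d,\qquad f_x=\ell_xM+g_x+O(b). \tag{5.6}$$

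Call $S$ *small* if $\|S\|_-\lesssim\delta\mathcal D^{1/2}+\|b\|$. The following terms are small.

* **First-order products.** These are products or collision terms with one factor among $f,\ell,\tilde G,H,H_x$ and the other among $F_x,G,G^S,U_x,U_t$. Each factor is $O(\delta)$ in $\sup_x|\cdot|$. So (5.6) and Lemma 7(3) bound them pointwise by $O(b+\delta d)$.
* **Collision terms of the pairs $(G,f_x)$, $(G,H_{xx})$ and $(H,F_{xx})$.** Use $\sup|G|_+\lesssim\delta+\mathcal D^{1/2}$, $\sup|H|_+\lesssim\mathcal D^{1/2}$, $\|f_x\|+\|H_{xx}\|\lesssim\delta$ and $F_{xx}=f_x+O(w_S^2)$.
* **Field terms.** These are $\partial_x^iE\,\partial_1\partial_x^j(G,H)$ with $i+j\le2$ and $j\le1$, $\partial_x^iE\,\partial_1F_x$ with $i\le1$, and $E\partial_1\mathsf F''$. Put one factor in $L^\infty_x$ and use (2.1) or (5.4).
* **Shock terms.** These are $\tilde Q(F-\mathsf F,\mathsf F')$, $(\mathcal T\mathsf x-\xi_1+\mathsf s)\mathsf F''$ and their $x$-derivatives. They are $O(b+\delta d)$ by (5.3). Indeed, up to the other shock, $F-\mathsf F=M-\mathsf M+\tilde G$ and $(F-\mathsf F)_x=f+(1-\mathsf x_x)\mathsf F'$.

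Write $\mathrm{Err}$ for any quantity that is $O(\delta\mathcal D+\mathcal C+(\mathcal C\mathcal D)^{1/2})$.

### 5.2 The derivative of $F$

Differentiating (1.1) and the profile equation gives $\mathcal Tf=Lf+S$ with

$$S=\tilde Q(G,f)-(E\partial_1H)_x+\sum\big[\tilde Q(F-\mathsf F,\mathsf F')-(\mathcal T\mathsf x-\xi_1+\mathsf s)\mathsf F''\big].$$

Both $S$ and $S'=S-\ell\,\mathcal TM$ are small, and

$$\ell_tM+P(\xi_1\ell_xM+\xi_1g_x)=PS',\qquad g_t+(\xi_1\ell_xM+\xi_1g_x)^\perp=Lg+S'^\perp. \tag{5.7}$$

Multiplying the first equation by $\ell$ yields

$$\frac12\frac d{dt}\iint\ell^2M=\iint\xi_1\ell_xg+\iint\ell S-\frac12\iint\ell^2\,\mathcal TM.$$

The $\tilde Q$ terms have zero moments, so $|\iint\ell S|\lesssim\int|\ell|(b_S+d^2)$. This is $\mathrm{Err}$ by (2.3). Next,

$$\mathcal TM=(\xi_1M_x)^\perp-P(\xi_1G_x+E\partial_1H)=(\xi_1\ell M)^\perp+O(w_S^2+d).$$

The cubic form $\int\ell^2(\xi_1\ell M)^\perp d\xi$ vanishes when the velocity component $V^u$ is zero, because the integrand is then odd in $\xi-u$. So it is $O(|V^u||V|^2)$. By (2.3), $\iint\ell^2\,\mathcal TM=\mathrm{Err}$.

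Pair the second equation of (5.7) with $g$. By (4.1), $((\xi_1\ell_xM)^\perp,g)$ differs from $\int\xi_1\ell_xg$ by at most $C\sqrt\varepsilon|\ell_x||g|$. Also $|(P(\xi_1g_x),g)|\le C\sqrt\varepsilon|g_x||g|$. The terms $\iint\xi_1\ell_xg$ cancel, and

$$\frac12\frac d{dt}\Big(\iint\ell^2M+\|g\|^2\Big)+c\|g\|_+^2\le C\sqrt\varepsilon\,\mathcal D_0+\mathrm{Err}. \tag{5.8}$$

Differentiating once more shows that $\mathcal Tf_x+E\partial_1H_{xx}-Lf_x$ is small. By (4.6),

$$\frac12\frac d{dt}\|f_x\|^2+c\|g_x\|_+^2\le C\sqrt\varepsilon\,\mathcal D_0+\mathrm{Err}-\int E(\partial_1H_{xx},f_x)\,dx. \tag{5.9}$$

It remains to recover $\ell_x$. Let $\ell'=(\ell_1,\dots,\ell_4)$. The function $(\xi_1\ell M)^\perp$ vanishes only when $\ell$ is constant in $\xi$. Hence $\int\xi_1\ell_x(\xi_1\ell_xM)^\perp d\xi\ge c|\ell'_x|^2$. By (5.7), $|\ell_t|\le C(|\ell_x|+|g_x|+|S'|_-)$. Thus $I_1=\iint\xi_1\ell_xg$ satisfies

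$$I_1'=\iint\xi_1(\ell_xg_t-\ell_tg_x)\le-c\|\ell'_x\|^2+C(\|\ell_x\|+Y_1)Y_1+\mathrm{Err},\qquad Y_1=\|g\|_++\|g_x\|_+.$$

Since $P(\xi_1M)=\xi_1M$, (5.7) also gives $|\ell_{1t}+\ell_{0x}|+|\ell_{0t}|\le C(|\ell'_x|+|g_x|+|S'|_-)$. So $I_2=\int\ell_1\ell_{0x}$ satisfies

$$I_2'\le-\tfrac12\|\ell_{0x}\|^2+C\|\ell'_x\|^2+CY_1^2+\mathrm{Err}.$$

For a small $\beta_1>0$ independent of $\varepsilon$, we get

$$(I_1+\beta_1I_2)'+c\|\ell_x\|^2\le CY_1^2+\mathrm{Err}. \tag{5.10}$$

### 5.3 The charge and the field

For $i\le2$ put $h=\partial_x^iH$, $e=\partial_x^iE$, $n=\int h$ and $j=\int(\xi_1-u_1)h=\int(\xi_1-u_1)h^\circ$. Then

$$\mathcal Th+e\,\partial_1M=L'h+S_i,\qquad e_x=n,\qquad e_t+u_1e_x=-j.$$

Here $S_0=Q(H,G)-E\partial_1G$. By the list in §5.1, $S_0$, $S_1$ and $S_2+E\partial_1f_x$ are small.

We have $\partial_1M=-(\xi_1-u_1)M/\theta$. By (4.1), the field term in $\frac d{dt}\|h\|^2$ cancels against $\frac d{dt}\int e^2/\theta$ up to a factor $C\sqrt\varepsilon+O(\delta)$. Hence

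$$\frac12\frac d{dt}\Big(\|h\|^2+\int\frac{e^2}\theta\Big)+c\|h^\circ\|_+^2\le\big(C\sqrt\varepsilon+O(\delta)\big)(\|h\|_+^2+\|e\|^2)+\int(S_i,h)\,dx.$$

The equation for $j$ is

$$j_t+\Big(\theta n+\int\xi_1(\xi_1-u_1)h^\circ\Big)_x=\rho e+\int(\xi_1-u_1)(L'h^\circ+S_i)+O(\delta|h|).$$

Multiply by $-e$ and use $e_x=n$. This gives

$$-\frac d{dt}\int ej+c(\|n\|^2+\|e\|^2)\le C\|h^\circ\|_+^2+O(\delta)\|h\|^2+C\Big\|\int(\xi_1-u_1)S_i\Big\|^2.$$

For $i=2$, the moment of $E\partial_1f_x$ is $O(\delta|f_x|)$ after integration by parts in $\xi$. Adding a small multiple of this inequality to the previous one, we get functionals $\mathcal H_i\simeq\|h\|^2+\|e\|^2$ with

$$\mathcal H_i'+c(\|h\|_+^2+\|e\|^2)\le\mathrm{Err}-\mathbf 1_{i=2}\int E(\partial_1f_x,H_{xx})\,dx. \tag{5.11}$$

For $i=0$ we have the sharper bound $\|S_0\|_-\lesssim\delta(\|H\|_++\|E\|)+\mathcal D^{1/2}\|H\|$. Therefore

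$$\mathcal H_0'+c\mathcal H_0\lesssim\mathcal D\,\mathcal H_0. \tag{5.12}$$

### 5.4 Proof of Proposition 8 for VPB

The last terms of (5.9) and (5.11) add up to $\iint Ef_xH_{xx}\,\partial_1(1/N)=\mathrm{Err}$. Add (5.8), (5.9), the three inequalities (5.11), and a small multiple of (5.10) that is independent of $\varepsilon$. Then fix $\varepsilon$ so small that $C\sqrt\varepsilon\,\mathcal D_0$ is absorbed. This gives $\mathcal E_0'+c\mathcal D_0\le\mathrm{Err}$, where

$$\mathcal E_0\simeq\|f\|^2+\|f_x\|^2+\sum_{i\le2}\|\partial_x^i(H,E)\|^2.$$

From now on all constants may depend on $\varepsilon$.

We have $G_t=LG+Q(G,G)-(\xi_1F_x+E\partial_1H)^\perp$. Subtract the same equation for each shock and use (5.3). Up to small terms,

$$R_t=LR-(\xi_1g)^\perp-L^{-1}(\xi_1\ell_tM)^\perp.$$

Hence $\frac d{dt}\|R\|^2+c\|R\|_+^2\le C\mathcal D_0+\mathrm{Err}$. Put $\mathcal E=\mathcal E_0+\beta_2\|R\|^2$ with $\beta_2$ small. Then $\mathcal E'+c\mathcal D\le\mathrm{Err}$. For small $\delta$, Young's inequality gives the first part of (5.1).

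By the definition of the Chapman–Enskog coefficients, the fluxes $\tau$ and $q$ of $L^{-1}(\xi_1\ell M)^\perp$ are $\mu V^u$ and $\kappa V^\theta$. So $|\tau^\sharp|+|q^\sharp|\lesssim|R|+b$. Also $|(\tau-\tau^S)_y|+|\tilde u_{yy}|\lesssim d+b$ and $|\mathsf f|+|\mathsf g|\lesssim|E||H|$. This proves the second part of (5.1). The bounds (5.2) follow from (5.5), (5.6) and $\|w_S^2\|^2\lesssim\delta_S^3$. ∎

### 5.5 Proof of Proposition 8 for NSF

In the mass coordinate, write the system as

$$U_t+A(U)U_y=B(U)U_{yy}+\mathsf q(U)(U_y,U_y).$$

The matrix $B$ is diagonal, with positive entries except for a zero in the $v$ position. The quadratic term $\mathsf q$ has no $v$ component. The matrix $A_0=\operatorname{diag}(p/v,1,1,1,c_v/\theta)$ symmetrizes $A$, whose nonzero entries all lie in the row or column of $u_1$.

Subtracting the shock equations, we see that $f=\tilde U_y$ solves

$$f_t+(Af)_y=(Bf_y+S_1)_y+S_2.$$

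Here $S_1$ has no $v$ component, $|S_1|\lesssim b$, $|S_2|\lesssim b_S$ and $|S_{1y}|+|S_{2y}|\lesssim b+\delta|f_y|$. Let $f'=(f^u,f^\theta)$ and $\mathcal D=\|f_y\|^2+\|f'_{yy}\|^2$.

Test the equation with $A_0f$. We have $|\partial_tA_0|\lesssim|f^u|+w_S^2+|f'_y|+b$. By this bound and the structure of $A$, every undifferentiated cubic term contains a factor $f^u$ or $w_S^2$. So (2.3) gives

$$\frac d{dt}\int f\cdot A_0f+c\|f'_y\|^2\le\mathrm{Err}.$$

Test the differentiated equation with $A_0f_y$, integrating the parabolic term by parts. Using $\|f'_y\|_\infty\lesssim\mathcal D^{1/2}$ and $|U_y||f|\lesssim b$, we get

$$\frac d{dt}\int f_y\cdot A_0f_y+c\|f'_{yy}\|^2\le\mathrm{Err}.$$

The equations for $f^{u_1}$ and $f^v$ give

$$-\frac d{dt}\int f^{u_1}f^v_y+c\|f^v_y\|^2\le C\|f'_y\|_{H^1}^2+\mathrm{Err}.$$

Add the first two inequalities and a small multiple of the third. This gives $\mathcal E\simeq\|f\|_{H^1}^2$ with $\mathcal E'+c\mathcal D\lesssim\mathcal C$. Since $\tau^\sharp,q^\sharp=O(b)$ and $(\tau-\tau^S)_y=O(|f_y|+b)$, the remaining claims follow. ∎

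## 6. Proofs of the theorems

### 6.1 Velocity derivatives and local existence

**Lemma 9.** *Under (2.1) there is $\mathcal V\simeq\sum_\partial\|\partial(G,H)\|^2$, with $\partial\in\{\partial_1,\partial_1\partial_x,\partial_1^2\}$, such that*

$$\mathcal V'+c\mathcal V\lesssim\mathcal E+\mathcal D+\delta_S^3.$$

*Proof.* Let $\mathcal V_+$ be the same sum with the norms $\|\cdot\|_+$, and let $Y^2=\mathcal E+\mathcal D+\delta_S^3$. By §5.1, $\|\partial_x^i(G,H)\|_+\lesssim Y$ for $i\le2$, and $\|(U_x,U_t)\|_{H^1}\lesssim Y$. Apply $\partial$ to

$$\mathcal TG+E\partial_1H=LG+Q(G,G)-\mathcal TM,\qquad\mathcal TH+E\partial_1G=L'H+Q(H,G)-E\partial_1M,$$

and pair with $\partial G$ and $\partial H$. Since $P\partial G=0$ and $\int\partial H=0$, Lemma 7 yields the dissipation $c\|\partial(G,H)\|_+^2$. The top-order field terms combine as in §5.4, and together with the commutators containing $E_x$ they are $O(\delta\mathcal V)$.

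The Leibniz rule holds for $Q$. In each quadratic term one factor has at most one derivative and so lies in $H^1_x$. These terms therefore have $\|\cdot\|_-$ norm $\lesssim\delta(\mathcal V_+^{1/2}+Y)$.

The sources $\partial\,\mathcal TM$ and $\partial(E\partial_1M)$ are $O(Y)$. The commutators with $\mathcal T$, $L$ and $L'$ are bounded by $CY$ plus multiples of the $\|\cdot\|_+$ norms of derivatives that come earlier in the list $\partial_1,\partial_1\partial_x,\partial_1^2$. Summing with rapidly decreasing coefficients proves the lemma. ∎

**Lemma 10.** *There are $\delta_1,t_1>0$ such that data for (1.1) with $U\in\mathcal K'$ and $\mathcal A\le\delta_1$ generate a unique solution for a time $t_1$ with*

$$F-F(t_0),\ H\in C_t\mathcal X,\qquad E\in C_tH^2,\qquad\langle\xi\rangle^{1/2}(G,H)\in L^2_t\mathcal X,$$

*the norms being taken in $x$. The solution preserves $F\pm H\ge0$.*

*Proof.* Let $M^0$ be the Maxwellian of a unit-scale mollification of $U(t_0)$, and $\nu$ its collision frequency. Initially $\mathbf f=(F-M^0,H)$ is $O(\delta_1)$ in $\mathcal X$.

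We iterate. Keep $\mathcal T\pm E^n\partial_1+\nu$ on the left, acting on the sum and the difference of the components of $\mathbf f^{n+1}$. Evaluate all other terms at step $n$, and set $E^{n+1}_t=-\int\xi_1H^n$.

Use (4.4) with $N=\langle\xi\rangle^{-2k}$, and Lemma 7(3). In the norm of $\mathcal X$, give derivatives rapidly decreasing weights, so that the lower-order commutators are absorbed. Write $\|\cdot\|$ for this norm, and $\|\cdot\|_\nu$ when each derivative carries the extra factor $\sqrt\nu$. While $\mathbf f^n$ and $E^n$ are $O(\delta_1)$,

$$\frac d{dt}\|\mathbf f^{n+1}\|^2+\|\mathbf f^{n+1}\|_\nu^2\le\tfrac78\|\mathbf f^n\|_\nu^2+C\big(\|\mathbf f^{n+1}\|^2+\|\mathbf f^n\|^2+\|E^n\|_{H^2}^2+\delta_1^2\big).$$

So the iterates remain $O(\delta_1)$ for a short time.

Their differences satisfy the same inequality without derivatives and without the term $\delta_1^2$. The constant $C$ is replaced by $C(1+\|\mathbf f^n\|_\nu^2+\|\mathbf f^{n-1}\|_\nu^2)$, whose time integral is small. Hence the iterates converge, and the same estimate gives uniqueness.

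The limit solves damped transport equations with sources in $\langle\xi\rangle^{1/2}L^2_t\mathcal X$. Friedrichs mollification gives continuity in $\mathcal X$ and justifies the energy identities used above. The constraint $E_x=\int H$ propagates.

For positivity, let $g_\pm$ be the negative parts of $(F\pm H)/2$. Up to collision terms bilinear in $g_\pm$ and $|\mathbf f|$,

$$(\mathcal T\pm E\partial_1+\nu)g_\pm\le Q^+\big(M^0,\tfrac32g_\pm+\tfrac12g_\mp\big).$$

The coefficient matrix has norm $2$, so (4.4) applies. The squared weighted $L^2$ norm $Y$ of $(g_+,g_-)$ satisfies $Y'\le C(1+\|\mathbf f\|_\nu^2)Y$. It vanishes for all time if it vanishes initially. ∎

For NSF, local existence in $H^2$ is classical [27], and we put $\mathcal V=0$.

### 6.2 Proof of Theorems 1 and 2

Assume (2.1) on a time interval. By Propositions 5 and 8, for a large fixed $K$,

$$(\mathcal F+K\mathcal E)'+c(D+\mathcal D)\le C\big(\delta D+t^{-3/4}D^{1/2}+t^{-4/3}\big).$$

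Fix $\delta$ small. After absorbing the terms in $D$ on the left, the right side is $Ct^{-4/3}$. By (5.2),

$$\|\Phi\|^2+\mathcal E\le C(\mathcal F+K\mathcal E)+Ct^{-1/2}.$$

Put $\epsilon^2=\mathsf N(t_0)^2+t_0^{-1/3}+\delta_S^3$. Since $\|\bar U_y\|_{H^1}^2\lesssim t^{-1/2}+\delta_S^3$, we have $\|\Phi\|+\mathcal A\lesssim\epsilon$ at time $t_0$. Integration gives

$$\|\Phi(t)\|^2+\mathcal E(t)+\int_{t_0}^t(D+\mathcal D)\le C\epsilon^2. \tag{6.1}$$

Lemma 9 now gives $\mathcal V\le C\epsilon^2$. Since $\mathcal A^2\lesssim\mathcal E+\mathcal V+\delta_S^3$, it follows that $\|\Phi\|+\mathcal A\le C\epsilon$. For small $\delta_0$ and large $T_0$ this is less than $\delta/2$. By continuity and local existence, the solution is global and (1.4) holds.

By (6.1), $\mathcal C$ is integrable in time, and $\mathcal E'\lesssim\mathcal C$. The last bound in (5.2) shows that $\liminf\mathcal E=0$. Hence $\mathcal E\to0$.

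We have $\sup_x|\tilde G|^2\lesssim\|\tilde G\|\,\|\tilde G_x\|$, with $\|\tilde G\|^2\lesssim\mathcal E$ and $\|\tilde G_x\|^2\lesssim\min(1,\mathcal D+\mathcal C)$. So $\sup_x|\tilde G|$ tends to zero and lies in $L^4_t$.

Likewise $\|\Phi\|_\infty^4\lesssim D$ is integrable. It is uniformly continuous in time, because $\|\Phi_t\|$ and $\|\Phi_y\|$ are bounded. So it tends to zero. Since

$$F-M_{\bar U}-G^S=M_U-M_{\bar U}+\tilde G,\qquad|\dot X_\pm|\lesssim\|\Phi\|_\infty,$$

the convergence statements follow. Finally, (5.12), (6.1) and $E_x=\int H$ give the exponential decay of $H$ and $E$. ∎

### 6.3 Proof of Corollary 3

Since $X_\pm=o(t)$, the function $U(t,\zeta t)$ converges to the Lagrangian Riemann solution $U^L(\zeta)$, uniformly away from its jumps. On the same sets $G^S\to0$.

The Eulerian position satisfies $x_y=v$ and $x_t(t,0)=u_1(t,0)\to u_*$. Hence

$$\frac{x(t,\zeta t)}t\to u_*+\int_0^\zeta v^L$$

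locally uniformly in $\zeta$. The limit is the change of variable that takes $U^L$ to $U^E$. All these maps are uniformly bi-Lipschitz, and $U^L$ is constant near $\pm\infty$. This proves the first claim. The second follows by rescaling. ∎
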